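\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ms}{\R^{n\times n}_{\mathrm{sym}}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\begin{center}
{\Large Strong minimizers for Griffith energies with $p$-growth\\[1mm] in every dimension}\\[5mm]
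Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.85\textwidth}
We study the Griffith fracture energy with an elastic density of the form $(\C\xi\cdot\xi+\mu)^{p/2}$. For $\mu>0$ we prove that there is a minimizer with closed crack and $C^1$ displacement, in every dimension and for every $p>1$. For $p\ne2$ this was known only in dimensions two and three, by means of a decay estimate for uncracked minimizers. We show that this estimate can fail in high dimension, and we work instead with an excess that includes the area of the crack. The condition $\mu>0$ cannot be dropped: for $\mu=0$, any $p\neq 2$ and large dimension, we find a tensor $\C$ and a bounded datum for which no strong minimizer exists.
\end{minipage}
\end{center}

\section{Introduction}

In the variational theory of brittle fracture \cite{FM}, a cracked body at equilibrium minimizes the sum of its elastic energy and of a multiple of the area of the crack. We consider the energy
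\begin{equation}\label{e:E}
E_p[\Gamma,u]:=\int_{\Omega\setminus\Gamma}\big(f_\mu(e(u))+\kappa|u-g|^p\big)\,dx+2\beta\,\Hn(\Gamma\cap\Omega)
\end{equation}
on the class
\[
\calA:=\{(u,\Gamma):\ \Gamma\subset\overline\Omega\text{ closed},\ u\in C^1(\Omega\setminus\Gamma;\R^n)\}.
\]
Here $\Omega\subset\R^n$, $e(u)$ is the symmetric part of $\nabla u$, $p\in(1,\infty)$, $\mu\ge0$, and
\begin{equation}\label{e:fmu}
f_\mu(\xi):=\frac1p\Big((\C\xi\cdot\xi+\mu)^{p/2}-\mu^{p/2}\Big).
\end{equation}
The \emph{elasticity tensor} $\C$ is any symmetric, positive definite linear map of $\Ms$ into itself. Minimizers in $\calA$ are called strong. If $\Gamma$ is replaced by the jump set $J_u$, the direct method gives a weak minimizer in Dal Maso's space $GSBD^p(\Omega)$ \cite{DM}. It is a strong one provided that it is $C^1$ outside a closed set which exceeds $J_u$ only by an $\Hn$-negligible set.

For the scalar Mumford--Shah functional this passage is due to De Giorgi, Carriero, and Leaci \cite{DCL}. Conti, Focardi, and Iurlano \cite{CFI} carried it out for \eqref{e:E} when $n=2$, for all $p>1$ and $\mu\geq 0$, assuming $g\in W^{1,p}$ if $p>2$. Chambolle, Conti, and Iurlano \cite{CCI} settled the case $p=2$ in every dimension. Their approximation theorem, combined with the elliptic estimates of \cite{CFIreg}, also covers $n=3$ and $\mu>0$. Dirichlet conditions were treated by Chambolle and Crismale \cite{CC}. Friedrich, Labourie, and Stinson \cite{FLS} proved that the jump set is essentially closed for general surface densities and asymptotically quadratic bulk densities. For finer properties of the crack when $p=2$ see \cite{Lab,LLN} and the references there.

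These existence proofs all pass through the density lower bound $\Hn(J_u\cap B_r(x))\ge\vartheta r^{n-1}$. That bound is derived from the decay estimate
\begin{equation}\label{e:morrey}
\int_{B_\rho}|e(h)|^p\,dx\le c\,\rho^{\,n-1+\alpha}\int_{B_1}|e(h)|^p\,dx,\qquad \alpha>0,
\end{equation}
for Sobolev minimizers $h$ of $\int f_0(e(h))\,dx$. For general $p$, \eqref{e:morrey} is available only if $n\le3$. This is named as the obstacle in both \cite{CCI} and \cite{FLS}. Our main result removes the restriction on the dimension, and also the differentiability assumption on $g$.

\begin{theorem}\label{t:main}
Let $n\ge2$, let $\Omega\subset\R^n$ be a bounded open Lipschitz set, $p\in(1,\infty)$, $\kappa,\beta>0$, $g\in L^\infty(\Omega;\R^n)$, and let $\C$ be an elasticity tensor. Assume that $\mu>0$, or that $\mu=0$ and $n=2$. Then $E_p$ attains its minimum on $\calA$.
\end{theorem}

The second result shows that \eqref{e:morrey} could not have been used to prove Theorem~\ref{t:main}, and that the hypothesis on $\mu$ cannot be removed.

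\begin{theorem}\label{t:counter}
For every $p\in(1,\infty)\setminus\{2\}$ there is $n_0$ such that, for each $n\ge n_0$, some elasticity tensor $\C$ has the following two properties.
\begin{enumerate}
\item For every $\mu\ge0$ the functional $\int_{B_1}f_\mu(e(h))\,dx$ has an unbounded local minimizer $h\in W^{1,p}(B_1;\R^n)$. For some $\lambda>1$, the integral $\int_{B_\rho}|e(h)|^pdx$ is comparable to $\rho^{n-p\lambda}$ as $\rho\to0$.
\item Let $\mu=0$. For every nonempty bounded open Lipschitz set $\Omega$ and all $\kappa,\beta>0$ there is $g\in L^\infty(\Omega;\R^n)$ such that $E_p$ has no minimizer in $\calA$.
\end{enumerate}
\end{theorem}

Since $f_\mu$ does not depend on $\mu$ when $p=2$, we obtain a dichotomy. Strong minimizers exist for all dimensions, tensors and bounded data if and only if $\mu>0$ or $p=2$. Moreover, (i) gives a negative answer, for general $\C$, to the question of full regularity raised in \cite{CFI,CFIreg}. It is in contrast with Uhlenbeck's theorem \cite{Uh} for the integrand $|\nabla h|^p$.

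\begin{remark}
The tensor in Theorem~\ref{t:counter} is anisotropic and $n_0$ is large. We do not decide existence for $\mu=0$ when $n=3$, or when $n\geq 3$ and $\C$ is isotropic. In (ii) the weak minimizer has no jumps; it fails to be $C^1$ on a set of positive volume.
\end{remark}

The proof of Theorem~\ref{t:main} uses no density lower bound. We add $r^{-n}\Hn(J_u\cap B_r)$ to the excess used in the partial regularity theory of elliptic systems \cite{Giusti}. The central estimate, Proposition~\ref{p:comp}, concerns balls in which $r^{1-n}\Hn(J_u\cap B_r)$ is small. In such a ball $u$ differs from an uncracked minimizer by a small \emph{fraction of the excess}, however large the excess may be. We use this twice. Where the excess is small it decays, and so there is no crack nearby. The points of low crack density at which the excess never becomes small can be counted scale by scale, and they form a set of dimension less than $n-2$. The outcome, Theorem~\ref{t:struct}, holds for local minimizers and for a general class of convex densities.

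To build competitors we replace $u$ by a Sobolev function outside a small set, as in \cite{CCI} and in the theorem of Cagnetti, Chambolle, and Scardia \cite{CCS}. We need a pointwise bound on the strain of the replacement. We get it from the Korn--Poincar\'e inequality of Chambolle, Conti, and Francfort \cite{CCF}, by a Whitney construction modelled on Lipschitz truncation \cite{AF}.

The examples are built from equivariant maps, as are those of Ne\v{c}as \cite{Ne} and of \v{S}ver\'ak and Yan \cite{SY}. They have a complex degree of homogeneity, a device used by Frehse \cite{Fr} and Mooney \cite{Mo} for other equations. The difference here is that the integrand has the prescribed form \eqref{e:fmu}, so that only the constant tensor $\C$ is at our disposal.

Section~\ref{s:prelim} contains the elliptic estimates and the approximation result. In Section~\ref{s:exist} we study local minimizers and prove Theorem~\ref{t:main}. Theorem~\ref{t:counter} is proved in Section~\ref{s:counter}.

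\section{Preliminaries}\label{s:prelim}

We write $|A|$ for Lebesgue measure, $(F)_B$ for the mean of $F$ on $B$, and
\[
\osc(F,B):=\fint_B|F-(F)_B|^2dx .
\]
The Hardy--Littlewood maximal operator is $\calM$. A \emph{rigid motion} is an affine map $a$ with $e(a)=0$. The symbol $\simeq$ stands for two-sided bounds up to constants.

\subsection{Estimates for uncracked minimizers}

Fix $p\in(1,\infty)$ and $\mu\ge0$, and set $\br\xi:=(\mu+|\xi|^2)^{1/2}$. In Sections~\ref{s:prelim} and~\ref{s:exist} the density is any $f\in C^1(\Ms)$ with $f(0)=0$ and $Df(0)=0$, of class $C^2$ if $p\ge2$, which on $\{\br\xi>0\}$ is of class $C^3$ and satisfies
\begin{equation}\label{e:hyp}
\Lambda^{-1}\br\xi^{p-2}|\eta|^2\le D^2f(\xi)\eta\cdot\eta\le\Lambda\br\xi^{p-2}|\eta|^2,\qquad |D^3f(\xi)|\le\Lambda\br\xi^{p-3}.
\end{equation}
The function $f_\mu$ is an example. In this subsection constants depend on $n,p,\mu,\Lambda$.

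Let $V(\xi):=\br\xi^{(p-2)/2}\xi$, which is a homeomorphism of $\Ms$, and write $V_u:=V(e(u))$. For $\ell\ge0$ let $\varphi_\ell(t):=(\ell+t)^{p-2}t^2$. We use the standard inequalities (see \cite{DE} and \cite[Section~2]{CFIreg})
\begin{gather}
|V(\eta)-V(\xi)|^2\simeq\varphi_{\br\xi}(|\eta-\xi|)\simeq f(\eta)-f(\xi)-Df(\xi)\cdot(\eta-\xi),\label{e:V}\\
|Df(\eta)-Df(\xi)|\le c\,(\br\xi+|\eta-\xi|)^{p-2}|\eta-\xi|,\qquad \br\xi^p\simeq\mu^{p/2}+|V(\xi)|^2.\label{e:Df}
\end{gather}
The function $\varphi_\ell(t)/t^{p\wedge2}$ is nondecreasing and $\varphi_\ell(t)/t^{p\vee2}$ is nonincreasing. Hence Young's inequality and the maximal theorem hold uniformly in $\ell$: for $\nu>0$ and $s,t\ge0$,
\begin{gather}
(\ell+s)^{p-2}s\,t\le\min\big\{\nu\varphi_\ell(s)+c_\nu\varphi_\ell(t),\ c_\nu\varphi_\ell(s)+\nu\varphi_\ell(t)\big\},\label{e:young}\\
\int_{\R^n}\varphi_\ell(\calM F)\,dx\le c\int_{\R^n}\varphi_\ell(|F|)\,dx.\label{e:max}
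\end{gather}

We call $h\in W^{1,p}(B;\R^n)$ \emph{$f$-harmonic} if $\Div Df(e(h))=0$ in the ball $B$. Equivalently, $h$ minimizes $\int_Bf(e(\cdot))\,dx$ for its boundary values. We need one known estimate for such maps.

\begin{proposition}[{\cite[Propositions 3.1 and 3.3]{CFIreg}, with $\kappa=0$}]\label{p:cacc}
If $h$ is $f$-harmonic in $B_r$, then $V_h\in W^{1,2}_\loc(B_r;\Ms)$ and
\[
r^2\fint_{B_{r/2}}|\nabla V_h|^2dx\le c\osc(V_h,B_r).
\]
\end{proposition}

By the Sobolev--Poincar\'e inequality this is a reverse H\"older inequality for $\nabla V_h$ on all interior balls. Gehring's lemma \cite[Chapter~6]{Giusti} and Poincar\'e's inequality then give an exponent $q\in(1,2)$, fixed from now on, such that
\begin{equation}\label{e:gehring}
\Big(\fint_{B_{r/2}}\big(|r\nabla V_h|^{2q}+|V_h-\zeta|^{2q}\big)dx\Big)^{1/q}\le c\fint_{B_r}|V_h-\zeta|^2dx\quad\text{for all }\zeta\in\Ms .
\end{equation}
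The next lemma is the usual linearization argument. We include it because we need a threshold that is uniform in the size of the mean strain.

\begin{lemma}\label{l:decay}
There are $\alpha,c_0>0$ such that for every $\tau\in(0,1/4]$ there is $\eps>0$ with the following property. Let $h$ be $f$-harmonic in $B_r$, and assume that either $n=2$ or
\[
\osc(V_h,B_r)\le\eps\big(\mu^{p/4}+|(V_h)_{B_r}|\big)^2 .
\]
Then $\osc(V_h,B_{\tau r})\le c_0\tau^{2\alpha}\osc(V_h,B_r)$.
\end{lemma}

\begin{proof}
We may take $r=1$. If $n=2$, Poincar\'e's inequality and \eqref{e:gehring} give the claim with $\alpha=1-1/q$.

Let $n\ge3$ and $\alpha=1$. Suppose that the claim fails for some $\tau$, for maps $h_j$ and thresholds $\eps_j\to0$. Define $\xi_j$ by $V(\xi_j)=(V_{h_j})_{B_1}$, and put $\ell_j:=\br{\xi_j}$ and $\lambda_j^2:=\osc(V_{h_j},B_1)$. Both are positive, and $t_j:=\lambda_j\ell_j^{-p/2}\to0$. Set
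\[
w_j:=\frac{h_j-\xi_jx}{\ell_jt_j},\qquad Z_j:=\frac{V_{h_j}-V(\xi_j)}{\lambda_j},\qquad T_j:=\frac{Df(e(h_j))-Df(\xi_j)}{\ell_j^{p-1}t_j}.
\]
By \eqref{e:V} and \eqref{e:Df},
\[
|Z_j|^2\simeq(1+t_j|e(w_j)|)^{p-2}|e(w_j)|^2,\qquad |T_j|\le c(1+t_j|e(w_j)|)^{p-2}|e(w_j)|.
\]
Therefore, with $p'=p/(p-1)$,
\begin{equation}\label{e:dom}
|e(w_j)|^{p\wedge2}+|T_j|^{p'\wedge2}\le c(1+|Z_j|^2).
\end{equation}
By Proposition~\ref{p:cacc}, along a subsequence $Z_j\to Z$ in $L^2(B_{1/2})$ and almost everywhere. We may also assume that $\ell_j^{1-p/2}DV(\xi_j)\to\mathbb A$ and $\ell_j^{2-p}D^2f(\xi_j)\to\mathbb B$. These limits are positive definite, with bounds depending only on $p$ and $\Lambda$.

By \eqref{e:dom}, the sequence $e(w_j)(x)$ is bounded for a.e.\ $x\in B_{1/2}$. We apply Taylor's formula at $\xi_j$, using \eqref{e:hyp} and $|D^2V(\xi)|\le c\br\xi^{p/2-2}$. It gives $e(w_j)\to\mathbb A^{-1}Z$ and $T_j\to\mathbb B\mathbb A^{-1}Z$ almost everywhere, and then in $L^1(B_{1/2})$ by \eqref{e:dom}. By Korn's inequality $\mathbb A^{-1}Z=e(w)$ for some Sobolev map $w$, and $\Div\mathbb Be(w)=0$. Linear theory gives $\|\nabla Z\|_{L^\infty(B_{1/4})}\le c$. Thus $\osc(Z_j,B_\tau)\to\osc(Z,B_\tau)\le c_1\tau^2$, a contradiction if $c_0>c_1$.
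\end{proof}

\subsection{Approximation of \texorpdfstring{$GSBD^p$}{GSBDp} functions with a pointwise bound}

We refer to \cite{DM} for the space $GSBD(\Omega)$. Its elements have a countably rectifiable jump set $J_u$ and an approximate symmetric gradient $e(u)$. The latter is local: $e(u)=e(v)$ a.e.\ on $\{u=v\}$. The space $GSBD^p(\Omega)$ is defined by the further conditions $e(u)\in L^p$ and $\Hn(J_u)<\infty$.

The following inequality is due to \cite{CCF}. In this form it is \cite[Proposition~3.1]{CCI}, with exponent $1$, applied to a cube containing $B_\rho$ and followed by H\"older's inequality.

\begin{proposition}\label{p:ccf}
Let $k:=2\sqrt n$ and $w\in GSBD^p(B_{k\rho})$. There are a set $\omega\subset B_\rho$ and a rigid motion $a$ such that, with $c=c(n)$,
\[
|\omega|\le c\rho\,\Hn(J_w),\qquad\int_{B_\rho\setminus\omega}|w-a|\,dx\le c\rho\int_{B_{k\rho}}|e(w)|\,dx .
\]
\end{proposition}

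We also recall an elementary fact \cite[Lemma~3.1]{CFI}. If $a$ is affine, $D$ is a ball and $|\omega\cap D|\le|D|/4$, then
\begin{equation}\label{e:affine}
\sup_D|a|\le\frac{c}{|D|}\int_{D\setminus\omega}|a|\,dx .
\end{equation}

\begin{proposition}\label{p:repl}
There are $\eta_0,c>0$, depending only on $n$, with the following property. If $w\in GSBD^p(B_r)$ and $\Hn(J_w)\le\eta_0r^{n-1}$, then there is $v\in W^{1,p}(B_{r/2};\R^n)$ such that
\begin{enumerate}
\item $|\{v\ne w\}\cap B_{r/2}|\le c\,\Hn(J_w)^{n/(n-1)}$;
\item $|e(v)|\le c\calM(e(w))$ and $|v|\le c\calM w+cr\calM(e(w))$ a.e.\ in $B_{r/2}$.
\end{enumerate}
In (ii), $w$ and $e(w)$ are extended by zero outside $B_r$.
\end{proposition}

\begin{proof}
By scaling let $r=2$. For a constant $\eta=\eta(n)$ to be chosen, consider the closed set
\[
F:=\{x\in\R^n:\ \Hn(J_w\cap B_\rho(x))\le\eta\rho^{n-1}\text{ for all }\rho>0\}.
\]
By Vitali's lemma, $\R^n\setminus F$ is covered by balls of radii $5r_i$ with $\eta\sum r_i^{n-1}\le\Hn(J_w)$. Hence
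\begin{equation}\label{e:F}
|\R^n\setminus F|\le c\big(\Hn(J_w)/\eta\big)^{n/(n-1)}.
\end{equation}
For $s>0$ let $\rho(x):=(\dist(x,F)+s)/10$. If $\eta_0/\eta$ and $s$ are small, then \eqref{e:F} gives $|F\cap B_1|>0$ and $2k\rho<1$ everywhere.

Take a maximal family of points $x_i\in\overline B_1$ such that the balls $B_{\rho_i/10}(x_i)$ are disjoint, where $\rho_i:=\rho(x_i)$. The family is finite. Since $\rho$ is $\frac1{10}$-Lipschitz, the balls $B_{\rho_i/2}(x_i)$ cover $\overline B_1$, and the balls $B^i:=B_{\rho_i}(x_i)$ have bounded overlap. Let $(\psi_i)$ be a smooth partition of unity on $B_1$ subordinate to $(B^i)$, with $|\nabla\psi_i|\le c/\rho_i$. Let $a_i$ and $\omega_i\subset B_{2\rho_i}(x_i)$ be given by Proposition~\ref{p:ccf} on $B_{2k\rho_i}(x_i)$, and define
\[
v_s:=\sum_i\psi_ia_i .
\]
The ball $B_{2k\rho_i}(x_i)$ lies in a ball of radius $(2k+10)\rho_i$ centered in $F$. Thus $|\omega_i|\le c\eta\rho_i^n$.

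Fix $x\in B_1$ and let $D:=B_{\rho(x)/2}(x)$. If $x\in B^i$, then $\rho_i\simeq\rho(x)$ and $D\subset B_{2\rho_i}(x_i)$. We choose $\eta$ so that $|\omega_i|\le|D|/8$ in this situation. Moreover
\begin{equation}\label{e:ai}
\frac1{|D|}\int_{D\setminus\omega_i}|w-a_i|\,dy\le c\rho(x)\calM(e(w))(x).
\end{equation}
By \eqref{e:affine} it follows that, for $x\in B^i\cap B^j$,
\[
|a_i(x)-a_j(x)|\le c\rho(x)\calM(e(w))(x),\qquad|a_i(x)|\le c\calM w(x)+c\calM(e(w))(x).
\]
Since $e(v_s)=\sum_i\nabla\psi_i\odot(a_i-a_j)$ for any $j$, the function $v_s$ satisfies (ii).

Now let $x\in F\cap B_1$ be a point of approximate continuity of $w$ with $\calM(e(w))(x)<\infty$. Then $\rho(x)=s/10$. Given $\nu>0$, for small $s$ we have $|w-w(x)|\le\nu$ on seven eighths of $D$. So \eqref{e:affine} and \eqref{e:ai} give
\[
|v_s(x)-w(x)|\le c\nu+cs\calM(e(w))(x).
\]
Hence $v_s\to w$ a.e.\ in $F\cap B_1$ as $s\to0$.

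Since $\calM(e(w))\in L^p$, Korn's inequality provides rigid motions $b_s$ such that $v_s-b_s$ converges, along a sequence $s\to0$, weakly in $W^{1,p}(B_1)$ and almost everywhere. Then $b_s$ converges on a set of positive measure, hence uniformly on $B_1$. So $v_s$ has a weak limit $v$, and $v=w$ a.e.\ in $F\cap B_1$. Property (i) follows from \eqref{e:F}, and (ii) is preserved by weak convergence.
\end{proof}

\section{Proof of existence of strong minimizers}\label{s:exist}

Let $\Omega\subset\R^n$ be bounded and open, $\kappa\ge0$, $\beta>0$, $g\in L^\infty(\Omega;\R^n)$, and let $f$ be as in \eqref{e:hyp}. The weak form of the energy is
\[
G(u,A):=\int_A\big(f(e(u))+\kappa|u-g|^p\big)dx+2\beta\,\Hn(J_u\cap A),\qquad G(u):=G(u,\Omega).
\]
In this section $u\in GSBD^p(\Omega)$ is a \emph{local minimizer}. This means that $G(u)<\infty$, and that $G(u)\le G(v)$ whenever $v\in GSBD^p(\Omega)$ and $\{v\ne u\}\Subset\Omega$. Constants may now also depend on $\kappa$, $\beta$ and $\|g\|_\infty$.

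Comparing $u$ with $u\chi_{\Omega\setminus B_r(x)}$ we obtain
\begin{equation}\label{e:upper}
\int_{B_r(x)}\big(|e(u)|^p+|V_u|^2+\kappa|u|^p\big)dy\le cr^{n-1}\qquad\text{if }B_r(x)\Subset\Omega,\ r\le1.
\end{equation}
With $\sigma:=\frac12\min\{p-1,\frac1{p-1}\}$ we define the excess
\[
\Phi(x,r):=\osc(V_u,B_r(x))+r^{-n}\Hn(J_u\cap B_r(x))+r^\sigma .
\]

\subsection{Comparison with uncracked minimizers}

\begin{proposition}\label{p:comp}
For every $\delta>0$ there is $\eps\in(0,1)$ with the following property. If $B_r(x)\Subset\Omega$, $r\le\eps$ and $\Hn(J_u\cap B_r(x))\le\eps r^{n-1}$, then there is an $f$-harmonic map $h$ in $B_{r/4}(x)$ such that
\[
\int_{B_{r/4}(x)}|V_u-V_h|^2dy+\Hn(J_u\cap B_{r/4}(x))\le\delta\,r^n\Phi(x,r).
\]
\end{proposition}

\begin{proof}
Let $x=0$ and $\Phi:=\Phi(0,r)$. We use two parameters $\nu,s\in(0,1/8)$, to be chosen at the end. Define $\xi$ by $V(\xi)=(V_u)_{B_r}$, and put $\ell:=\br\xi$, $\varphi:=\varphi_\ell$ and $M:=\calM((e(u)-\xi)\chi_{B_r})$. By \eqref{e:upper}, \eqref{e:V}, \eqref{e:Df} and \eqref{e:max},
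\begin{equation}\label{e:M}
\ell^p\le\frac cr,\qquad\int_{\R^n}\varphi(M)\,dy\le cr^n\Phi .
\end{equation}

\noindent\emph{Step 1. The competitor.}
Let $\eps\le\eta_0$. We apply Proposition~\ref{p:repl} to $u(y)-\xi y$ and add $\xi y$ to the result. This gives $v\in W^{1,p}(B_{r/2};\R^n)$ with
\begin{equation}\label{e:ev}
|e(u)-\xi|+|e(v)-\xi|\le cM\quad\text{a.e.\ in }B_{r/2}.
\end{equation}
We fix Borel representatives and set $\omega:=\{v\ne u\}\cap B_{r/2}$ and $\eps':=\eps^{1/(n-1)}$. Then $|\omega|\le c\eps'r\Hn(J_u\cap B_r)$, and so
\begin{equation}\label{e:omega}
|\omega|\le c\eps'r^n,\qquad\frac{|\omega|}r\le c\eps'r^n\Phi .
\end{equation}
By Fubini's theorem we can choose $t\in(r/4,r/2)$ such that, with $A:=B_t\setminus B_{t-sr}$,
\begin{equation}\label{e:t}
\Hn(\omega\cap\partial B_t)\le c\frac{|\omega|}r,\qquad\int_A\varphi(M)\,dy\le cs\,r^n\Phi .
\end{equation}
We may also require that $u$ and $v$ have the same approximate limit at $\Hn$-a.e.\ point of $\partial B_t\setminus\omega$.

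Let $h\in v+W_0^{1,p}(B_t;\R^n)$ be $f$-harmonic, and let $H:=|e(h)-\xi|$. Since $e(h)$ and $e(v)$ have the same mean on $B_t$, the minimality of $h$ and \eqref{e:V} give
\begin{equation}\label{e:H}
\int_{B_t}\varphi(H)\,dy\le c\int_{B_t}\varphi(|e(v)-\xi|)\,dy\le cr^n\Phi .
\end{equation}
The function $h\chi_{B_t}+u\chi_{\Omega\setminus B_t}$ belongs to $GSBD^p(\Omega)$. Up to an $\Hn$-null set, its jump set in $\overline B_t$ is contained in $\omega\cap\partial B_t$. By the minimality of $u$,
\[
\int_{B_t}\big(f(e(u))-f(e(h))\big)dy+2\beta\Hn(J_u\cap B_t)\le c\frac{|\omega|}r+I_2,
\]
where $I_2:=\kappa\int_{B_t}(|h-g|^p-|u-g|^p)_+\,dy$.

We bound the integral on the left from below by \eqref{e:V}, expanding $f$ around $e(h)$. In the linear term we use that $\int_{B_t}Df(e(h))\cdot(e(v)-e(h))\,dy=0$ and that $e(u)=e(v)$ a.e.\ outside $\omega$. With \eqref{e:ev} this yields
\begin{equation}\label{e:main}
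\int_{B_t}|V_u-V_h|^2dy+\Hn(J_u\cap B_t)\le c\Big(\frac{|\omega|}r+I_1+I_2\Big),
\end{equation}
where $I_1:=\int_{\omega\cap B_t}|Df(e(h))|\,M\,dy$.

\smallskip\noindent\emph{Step 2. The elastic error.}
By \eqref{e:Df}, $|Df(e(h))|\le c\ell^{p-1}+c(\ell+H)^{p-2}H$. From \eqref{e:young} we have $\ell^{p-1}M\le c\nu\varphi(M)+c_\nu\ell^p$. Hence, by \eqref{e:M} and \eqref{e:omega},
\[
\int_\omega\ell^{p-1}M\,dy\le c\nu r^n\Phi+c_\nu\frac{|\omega|}r\le(c\nu+c_\nu\eps')r^n\Phi .
\]
On the annulus $A$ we use the first form of \eqref{e:young}, together with \eqref{e:t} and \eqref{e:H}:
\[
\int_A(\ell+H)^{p-2}HM\,dy\le(c\nu+c_\nu s)r^n\Phi .
\]
Next we cover $B_{t-sr}$ by balls of radius $sr/2$ centered in it, and apply \eqref{e:gehring} with $\zeta=V(\xi)$. By \eqref{e:H} this gives $\int_{B_{t-sr}}\varphi(H)^qdy\le c_sr^n\Phi^q$. The second form of \eqref{e:young}, H\"older's inequality and \eqref{e:omega} then imply
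\[
\int_{\omega\cap B_{t-sr}}(\ell+H)^{p-2}HM\,dy\le\big(c\nu+c_{\nu,s}(\eps')^{1-1/q}\big)r^n\Phi .
\]
Altogether,
\begin{equation}\label{e:I1}
I_1\le\big(c\nu+c_\nu s+c_{\nu,s}(\eps')^{1-1/q}\big)r^n\Phi .
\end{equation}

\noindent\emph{Step 3. The fidelity term.}
We may assume $\kappa>0$. Proposition~\ref{p:repl}(ii), \eqref{e:upper} and $\ell^p\le c/r$ give $\int_{B_t}(|v|^p+|e(v)|^p)\,dy\le cr^{n-1}$. The same bound holds for $h$. Indeed, for $e(h)$ it follows from minimality, and then for $h$ from Korn's inequality $\|h-v\|_{L^p(B_t)}\le cr\|e(h)-e(v)\|_{L^p(B_t)}$.

In particular there is a rigid motion $a$ with $\int_{B_t}|h-a|^pdy\le cr^{n-1+p}$, and it satisfies $\sup_{B_t}|a|^p\le c/r$. Therefore
\[
\int_{\omega\cap B_t}|h-g|^pdy\le c\frac{|\omega|}r+cr^{n+p-1}.
\]
Outside $\omega$ we have $u=v$. Let $P:=(\fint_{B_t}|e(h)-e(v)|^pdy)^{1/p}$. By convexity and H\"older's inequality,
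\[
\int_{B_t\setminus\omega}(|h-g|^p-|u-g|^p)_+dy\le p\int_{B_t}|h-g|^{p-1}|h-v|\,dy\le cr^{n}\,r^{1/p}P .
\]
By \eqref{e:H}, $\fint_{B_t}\varphi(|e(h)-e(v)|)\,dy\le c\Phi$. If $p\ge2$, this gives $P\le c\Phi^{1/p}$. If $p<2$, we have $z^p\le c\varphi(z)$ for $z\ge\ell$ and $z^2\le c\ell^{2-p}\varphi(z)$ for $z<\ell$, so that $P\le c\Phi^{1/p}+c\ell^{1-p/2}\Phi^{1/2}$. Since $\ell^p\le c/r$, in both cases
\[
r^{1/p}P\le c(r\Phi)^{1/p}+c(r\Phi)^{1/2}\le\nu\Phi+c_\nu\big(r^{1/(p-1)}+r\big).
\]
Each of $r^{p-1}$, $r^{1/(p-1)}$ and $r$ is at most $r^{2\sigma}\le\eps^\sigma\Phi$. Thus
\begin{equation}\label{e:I2}
I_2\le(c\nu+c\eps'+c_\nu\eps^\sigma)r^n\Phi .
\end{equation}
We insert \eqref{e:omega}, \eqref{e:I1} and \eqref{e:I2} in \eqref{e:main}, and choose first $\nu$, then $s$, and finally $\eps$.
\end{proof}

\subsection{Decay of the excess and size of the singular set}

The \emph{singular set} $\Sigma_u$ consists of the points of $\Omega$ having no neighborhood in which $u$ agrees a.e.\ with a $C^1$ function. It is relatively closed and contains $J_u$. We set
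\[
N(x,r):=\mu^{p/4}+|(V_u)_{B_r(x)}|\quad\text{if }n\ge3,\qquad N(x,r):=1\quad\text{if }n=2 .
\]

\begin{proposition}\label{p:eps}
There is $\eps_0>0$ such that, if $B_r(x_0)\Subset\Omega$ and
\[
\Phi(x_0,r)\le\eps_0\min\{1,N(x_0,r)^2\},
\]
then $\Sigma_u\cap B_{r/2}(x_0)=\emptyset$.
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that there are $\tau\in(0,1/16]$ and $\eps_1>0$ such that, for $B_\rho(x)\Subset\Omega$, the condition
\begin{equation}\label{e:small}
\Phi(x,\rho)\le\eps_1\min\{1,N(x,\rho)^2\}
\end{equation}
implies $\Phi(x,\tau\rho)\le\frac14\Phi(x,\rho)$ and $N(x,\tau\rho)\ge\frac12N(x,\rho)$.

Let $\tau\leq 1/16$ and $\delta\le1$ be given. If $\eps_1$ is small, Proposition~\ref{p:comp} applies in $B_\rho(x)$. The map $h$ which it provides satisfies
\[
\fint_{B_{\rho/4}(x)}|V_h-(V_u)_{B_\rho(x)}|^2dy\le c\,\Phi(x,\rho)\le c\,\eps_1N(x,\rho)^2 .
\]
If $n\ge3$ and $\eps_1$ is small, it follows that $\mu^{p/4}+|(V_h)_{B_{\rho/4}(x)}|\ge N(x,\rho)/2$. Hence, for small $\eps_1$ and any $n$, Lemma~\ref{l:decay} applies to $h$ in $B_{\rho/4}(x)$ with ratio $4\tau$. We obtain
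\[
\Phi(x,\tau\rho)\le\big(c\tau^{2\alpha}+c\delta\tau^{-n}+\tau^\sigma\big)\Phi(x,\rho).
\]
We fix $\tau$ and then $\delta$ so that the bracket is at most $1/4$. Finally, $|N(x,\tau\rho)-N(x,\rho)|\le\tau^{-n/2}\Phi(x,\rho)^{1/2}$, and this is at most $N(x,\rho)/2$ if $\eps_1$ is small. The claim follows.

\smallskip\noindent\emph{Step 2.} By the claim, \eqref{e:small} passes from $\rho$ to $\tau\rho$. For $x\in B_{r/2}(x_0)$ we have
\[
\Phi(x,r/2)\le2^n\Phi(x_0,r),\qquad |N(x,r/2)-N(x_0,r)|\le2^{n/2}\Phi(x_0,r)^{1/2}.
\]
So \eqref{e:small} holds with $\rho=r/2$ if $\eps_0$ is small. By iteration there is $\alpha'>0$ such that
\[
\Phi(x,\rho)\le c(\rho/r)^{\alpha'}\qquad\text{for all }x\in B_{r/2}(x_0),\ \rho\le r/2 .
\]
The rectifiable set $J_u$ thus has $(n-1)$-dimensional density zero at every point of $B_{r/2}(x_0)$, and so it is $\Hn$-negligible there. By Proposition~\ref{p:repl}, $u\in W^{1,p}_\loc(B_{r/2}(x_0);\R^n)$. By Campanato's criterion $V_u$ is locally H\"older continuous in this ball, and hence so is $e(u)$. Korn's inequality gives
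\[
\fint_B|\nabla u-(\nabla u)_B|^pdy\le c\fint_B|e(u)-(e(u))_B|^pdy
\]
on interior balls $B$. A second use of Campanato's criterion shows that $\nabla u$ is locally H\"older continuous.
\end{proof}

\begin{remark}\label{r:sob}
Proposition~\ref{p:eps} also holds if $u$ is $f$-harmonic. One takes $h=u$ in Step~1.
\end{remark}

We now count the points at which the crack is sparse but the excess stays away from zero. Let
\[
\Theta(x):=\limsup_{r\to0}r^{1-n}\Hn(J_u\cap B_r(x)).
\]

\begin{proposition}\label{p:dim}
There is $\eps_*>0$ such that the set
\[
S:=\Big\{x\in\Omega:\ \Theta(x)<\eps_*,\ \liminf_{r\to0}\Phi(x,r)>0\Big\}
\]
is empty if $n=2$, and has Hausdorff dimension at most $n-1-q<n-2$ if $n\ge3$.
\end{proposition}

\begin{proof}
Let $\tau\in(0,1/16]$, to be fixed below, and let $\eps_*$ be given by Proposition~\ref{p:comp} for $\delta:=\tau^{n+2}$. For a positive integer $j$, let $S_j$ be the set of $x\in\Omega$ such that $\dist(x,\partial\Omega)>1/j$ and
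\[
\Hn(J_u\cap B_r(x))\le\eps_*r^{n-1},\qquad\Phi(x,r)\ge1/j\qquad\text{for all }r\le1/j .
\]
Then $S\subset\bigcup_jS_j$. Fix $j$, a point $x\in S_j$, and a radius $r\le\min\{\eps_*,1/j\}$ with $r^\sigma\le\tau^2/j$. Let $h$ be given by Proposition~\ref{p:comp} in $B_r(x)$.

Choose a maximal set of points $x_i\in S_j\cap B_{r/16}(x)$ with mutual distances at least $\tau r/16$. There are at most $c\tau^{-n}$ of them, and the balls $B_{\tau r/16}(x_i)$ cover $S_j\cap B_{r/16}(x)$. The balls $B^i:=B_{\tau r}(x_i)$ lie in $B_{r/8}(x)$ and overlap at most $c(n)$ times. Poincar\'e's inequality for $V_h$ gives
\[
\Phi(x_i,\tau r)\le c\tau^2\Big(\fint_{B^i}|r\nabla V_h|^{2q}dy\Big)^{1/q}+c\delta\tau^{-n}\Phi(x,r)+r^\sigma .
\]
The last two terms are bounded by $c\tau^2\Phi(x,r)$. We raise to the power $q$ and sum over $i$. Using \eqref{e:gehring} and $\osc(V_h,B_{r/4}(x))\le c\Phi(x,r)$, we find
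\[
\sum_i\Phi(x_i,\tau r)^q\le c_2\tau^{2q-n}\Phi(x,r)^q ,
\]
where $c_2$ does not depend on $\tau$ or $j$. We fix $\tau$ with $c_2\tau^{q-1}\le1$. Then the factor on the right is at most $\tau^{-d}$, where $d:=n-1-q$.

The same construction applies to each pair $(x_i,\tau r)$. After $k$ steps, $S_j\cap B_{r/16}(x)$ is covered by $N_k$ balls of radius $\tau^kr/16$ centered in $S_j$. Since the excess at each center is at least $1/j$,
\[
1\le N_k\le j^q\,\tau^{-kd}\,\Phi(x,r)^q .
\]
If $n=2$ then $d<0$, which is impossible, so $S_j=\emptyset$. If $n\ge3$ the set $S_j\cap B_{r/16}(x)$ has dimension at most $d$. Countably many such sets cover $S$.
\end{proof}

\begin{theorem}\label{t:struct}
Let $n\ge2$, $p\in(1,\infty)$, $\mu,\kappa\ge0$, $\beta>0$, $g\in L^\infty(\Omega;\R^n)$, and let $f$ be as in \eqref{e:hyp}. Let $u\in GSBD^p(\Omega)$ be a local minimizer of $G$.
\begin{enumerate}
\item Assume $\mu>0$ or $n=2$. Then $\{x\in\Sigma_u:\Theta(x)<\eps_*\}$ is empty if $n=2$, and has Hausdorff dimension less than $n-2$ if $n\geq 3$. Moreover
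\[
\Hn(\Sigma_u\setminus J_u)=0,\qquad\text{and in particular}\qquad\Hn(\Omega\cap\overline{J_u}\setminus J_u)=0 .
\]
\item If $\mu=0$, then $\liminf_{r\to0}\fint_{B_r(x)}|e(u)|^pdy=0$ for $\Hn$-a.e.\ $x\in\Sigma_u\setminus J_u$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $x\in\Sigma_u\setminus S$ satisfy $\Theta(x)<\eps_*$. Then $\Phi(x,r_k)\to0$ for some $r_k\to0$, and Proposition~\ref{p:eps} forces $N(x,r_k)\to0$. This is possible only if $\mu=0$ and $n\ge3$. In that case
\[
\fint_{B_{r_k}(x)}|e(u)|^pdy\le\Phi(x,r_k)+N(x,r_k)^2\to0 .
\]
Since $\Hn(J_u)<\infty$, we have $\Theta=0$ at $\Hn$-a.e.\ point of $\Omega\setminus J_u$ \cite[Theorem~2.56]{AFP}. Both assertions now follow from Proposition~\ref{p:dim}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Take $f=f_\mu$. Since $\kappa>0$, along a minimizing sequence for $G$ the quantities $\|u_k\|_{L^p}$, $\|e(u_k)\|_{L^p}$ and $\Hn(J_{u_k})$ are bounded. By \cite[Theorem~11.3]{DM}, a subsequence converges a.e.\ to some $u\in GSBD^p(\Omega)$, the strains converge weakly, and $\Hn(J_u)\le\liminf_k\Hn(J_{u_k})$. So $u$ minimizes $G$.

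The pair $(u,\overline{\Sigma_u})$ belongs to $\calA$, and $E_p[\overline{\Sigma_u},u]=G(u)$ by Theorem~\ref{t:struct}(i). If $(v,\Gamma)\in\calA$ has finite energy, then slicing shows that $v\in GSBD^p(\Omega)$, and clearly $J_v\subset\Gamma$. Hence
\begin{equation}\label{e:weakstrong}
G(v)\le E_p[\Gamma,v].
\end{equation}
Since $G(u)\le G(v)$, the pair $(u,\overline{\Sigma_u})$ is a minimizer.
\end{proof}

The same proof gives strong minimizers for every density $f$ as in \eqref{e:hyp} with $\mu>0$.

\section{Failure of existence in the degenerate case}\label{s:counter}

In this section $p\ne2$. We first construct singular minimizers for a functional of the full gradient on $\R^m$. We then regard them as anti-plane displacements in a space of larger dimension.

\subsection{Spiraling minimizers}

Let $m\ge3$. Let $H_l$ be the space of complex spherical harmonics of degree $l$ on $S^{m-1}$, and let $Y_l(\theta)\in H_l$ be the zonal harmonic with pole $\theta$, normalized by $|Y_l(\theta)|=1$. We use three classical facts \cite[Chapter~IV]{SW}.
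\begin{itemize}
\item The $H_l$ are irreducible and pairwise inequivalent representations of $O(m)$.
\item The map $Y_l:S^{m-1}\to H_l$ is equivariant, and its components form a basis of $H_l$.
\item The vectors of $H_l$ fixed by the stabilizer of $\theta$ are the multiples of $Y_l(\theta)$.
\end{itemize}
For an integer $K\ge1$ put $I:=\{2,4,\dots,2K\}$ and $\calV:=\bigoplus_{l\in I}H_l$. By the third fact, the equivariant maps $v:B_1\subset\R^m\to\calV$ are those of the form
\begin{equation}\label{e:equiv}
v(r\theta)=\big(\phi_l(r)Y_l(\theta)\big)_{l\in I},
\end{equation}
with complex-valued $\phi_l$.

\begin{proposition}\label{p:spiral}
There are $K$, $\lambda>1$, $m>p\lambda$, and an $O(m)$-invariant positive definite Hermitian form $Q$ on $\calV\otimes\R^m$ with the following property. For each $\mu\ge0$ there is an equivariant $v\in W^{1,p}(B_1;\calV)$ which minimizes
\[
\calF_\mu(v):=\int_{B_1}\big(\mu+Q(\nabla v)\big)^{p/2}dx
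\]
for its boundary values, and which satisfies $|v|\simeq|x|^{1-\lambda}$ and $|\nabla v|\simeq|x|^{-\lambda}$ near $0$.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to ordinary differential equations.}
Set
\[
(\partial\phi)_l^+:=\phi_l'-l\,\phi_l/r,\qquad(\partial\phi)_l^-:=\phi_l'+(l+m-2)\phi_l/r .
\]
The gradient of $\phi_lY_l$ is linear in $(\phi_l',\phi_l/r)$. It can therefore be written as $(\partial\phi)^+_lT_l^+(\theta)+(\partial\phi)_l^-T_l^-(\theta)$, with equivariant maps $T_l^\pm$ independent of $\phi_l$. The choices $\phi_l=r^l$ and $\phi_l=r^{2-m-l}$ give harmonic functions, and each annihilates one of the two terms. Derivatives of harmonic functions are harmonic, so $T_l^\pm$ is nonzero and has components in $H_{l\pm1}$.

It follows that $T_l^\pm=\iota_l^\pm Y_{l\pm1}$ for nonzero equivariant linear maps $\iota_l^\pm:H_{l\pm1}\to H_l\otimes\R^m$. By Schur's lemma these are injective and have orthogonal ranges. Every $A=(A_l)\in\calV\otimes\R^m$ thus decomposes uniquely as
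\[
A_l=\iota_l^+A_l^++\iota_l^-A_l^-+A_l^0,\qquad A_l^\pm\in H_{l\pm1},
\]
with $A_l^0$ orthogonal to both ranges. For $A=\nabla v$, with $v$ as in \eqref{e:equiv}, we have $A_l^0=0$ and $A_l^\pm=(\partial\phi)_l^\pm Y_{l\pm1}$.

Below, $k$ runs over $1,3,\dots,2K+1$. For any family $(A_l^\pm)_{l\in I}$ we write $A_{[k]}:=(A^+_{k-1},A^-_{k+1})$, omitting an entry if its index is not in $I$. Given positive definite Hermitian matrices $M_k$ of the corresponding size, one or two, we define
\[
Q(A):=\sum_l|A_l^0|^2+\sum_k\br{M_kA_{[k]},A_{[k]}} .
\]
Hermitian products are linear in the first variable. Both entries of $A_{[k]}$ lie in $H_k$, so $Q$ is well defined, invariant and positive definite. For equivariant $v$,
\[
Q(\nabla v)=\sum_k\br{M_k(\partial\phi)_{[k]},(\partial\phi)_{[k]}}
\]
depends only on $r$.

Let $b:=(\mu+Q(\nabla v))^{p/2-1}$, and define $S_l^\pm$ by $S_{[k]}:=M_k(\partial\phi)_{[k]}$. The Euler--Lagrange expression of $\calF_\mu$ at $v$ is itself equivariant, so it suffices to test it with equivariant maps. Hence, away from the origin, the Euler--Lagrange system is equivalent to
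\begin{equation}\label{e:ode}
\big(r^{m-1}b\,(S_l^++S_l^-)\big)'=r^{m-2}b\,\big((l+m-2)S_l^--l\,S_l^+\big),\qquad l\in I .
\end{equation}
If $m>p$, the origin has zero $p$-capacity. A solution of \eqref{e:ode} with $v\in W^{1,p}$ is then a weak solution in $B_1$, and a minimizer by convexity.

\smallskip\noindent\emph{Step 2. The case $\mu=0$.}
Let $\gamma:=-\lambda+i\lambda$, $\tilde\gamma:=-(p-1)\lambda+i\lambda$, and $\phi_l:=r^{1+\gamma}$ for all $l$. Then $(\partial\phi)_l^\pm=r^\gamma\xi_l^\pm$, where
\[
\xi_l^+:=-(l-1-\gamma),\qquad\xi_l^-:=l+m-1+\gamma .
\]
For complex numbers $z_l$, $l\in I$, put
\[
s_l^+:=(l-1-\tilde\gamma)z_l,\qquad s_l^-:=(l+m-1+\tilde\gamma)z_l .
\]
Suppose that $M_k\xi_{[k]}=s_{[k]}$ for all $k$. Then $bS_l^\pm=c\,r^{\tilde\gamma}s_l^\pm$ for a constant $c>0$. Equation \eqref{e:ode} becomes $(l+m-1+\tilde\gamma)s_l^+=(l-1-\tilde\gamma)s_l^-$, which holds.

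A positive definite Hermitian $M_k$ with $M_k\xi_{[k]}=s_{[k]}$ exists as soon as $t_k:=\br{s_{[k]},\xi_{[k]}}$ is real and positive. Indeed, one can add the orthogonal projection onto $\xi_{[k]}^\perp$ to $t_k^{-1}s_{[k]}s_{[k]}^*$. With $z_0=z_{2K+2}=0$, it therefore remains to solve
\begin{equation}\label{e:tk}
d_{k+1}z_{k+1}-a_{k-1}z_{k-1}=t_k>0\qquad\text{for all }k,
\end{equation}
where
\[
a_l:=(l-1-\tilde\gamma)(l-1-\bar\gamma),\qquad d_l:=(l+m-1+\tilde\gamma)(l+m-1+\bar\gamma).
\]
Define $c_1:=1$ and $c_{l+1}:=c_{l-1}d_l/a_l$ for $l\in I$. If there are positive numbers $t_k$ with $\sum_kc_kt_k=0$, then
\[
z_l:=\frac1{c_{l-1}d_l}\sum_{k<l}c_kt_k
\]
solves \eqref{e:tk}. Such $t_k$ exist whenever the complex numbers $c_k$ are not contained in any closed half-plane with $0$ on its boundary.

To arrange this, note that for fixed $l$
\[
\lim_{\lambda\to\infty}\lambda^{-2}a_l=(p-1-i)(1+i)=p+i(p-2).
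\]
The argument $\vartheta$ of this number satisfies $0<|\vartheta|<\pi/4$, because $p\ne2$. Moreover $m^{-2}d_l\to1$ as $m\to\infty$ for fixed $\lambda$. Choose $K$ with $K|\vartheta|>\pi$. The points $e^{-ij\vartheta}$, $0\le j\le K$, lie in no half-plane as above, and this property is stable under small perturbations. If we take first $\lambda>1$ and then $m>p\lambda$ large, each $c_{2j+1}/|c_{2j+1}|$ is as close to $e^{-ij\vartheta}$ as we wish. This fixes $Q$ and proves the claim for $\mu=0$.

\smallskip\noindent\emph{Step 3. The case $\mu>0$.}
Write $\phi(r)=r^{1+\gamma}\Psi(t)$ with $t=-\log r$, and let $\nu:=\mu r^{2\lambda}$. Then $(\partial\phi)_l^\pm=r^\gamma(\xi_l^\pm\Psi_l-\dot\Psi_l)$. Consequently
\[
bS_l^\pm=r^{\tilde\gamma}\big(\nu+\tilde Q(\Psi,\dot\Psi)\big)^{p/2-1}\tilde S_l^\pm(\Psi,\dot\Psi),
\]
with $\tilde Q$ a positive definite form and $\tilde S_l^\pm$ linear. All powers of $r$ cancel from \eqref{e:ode}. The coefficient of $\ddot\Psi$ is a multiple of the real Hessian of $(\nu+\tilde Q)^{p/2}$ in $\dot\Psi$. It is invertible near $(\Psi,\dot\Psi,\nu)=(\mathbf 1,0,0)$, where $\mathbf1:=(1,\dots,1)$. Near this point we obtain a smooth autonomous system
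\[
\ddot\Psi=\mathcal G(\Psi,\dot\Psi,\nu),\qquad\dot\nu=-2\lambda\nu .
\]
By Step~2, $(\mathbf1,0,0)$ is an equilibrium.

The coordinate $\nu$ is a left eigenvector of the linearization, with eigenvalue $-2\lambda<0$. It vanishes on the center and unstable subspaces, and so it does not vanish on the stable one. Hence the local stable manifold contains a trajectory with $\nu>0$. After a shift in time, $\nu=\mu e^{-2\lambda t}$ along it. This gives a solution of \eqref{e:ode} on some interval $(0,r_0]$, with $(\Psi,\dot\Psi)\to(\mathbf1,0)$ as $r\to0$. The map $v(r_0x)/r_0$ has the required properties.
\end{proof}

Next we interpolate between the zero solution and the unbounded one.

\begin{lemma}\label{l:lip}
There is $C>0$ such that for every $\bar\eps>0$ one can find $\eps\in(0,\bar\eps)$ and a Lipschitz minimizer $v$ of $\calF_1$, smooth in $B_1\setminus\{0\}$, such that
\begin{equation}\label{e:lip}
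\frac{|v|}{|x|}+|x||\nabla^2v|\le C|\nabla v|\ \text{ in }B_1\setminus\{0\},\qquad|\nabla v|\le C\ \text{ in }B_1\setminus B_{1/2},
\end{equation}
$\eps(1+|\nabla v|)\le1$ in $B_1$, and one of the following holds:
\begin{enumerate}
\item[(a)] $v$ is not $C^1$ in any neighborhood of $0$;
\item[(b)] $\eps\sup_{B_{1/2}}(1+|\nabla v|)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v^*$ be given by Proposition~\ref{p:spiral} for $\mu=1$. For $t\in[0,1]$ let $v_t$ be the minimizer of $\calF_1$ in $tv^*+W_0^{1,p}$. It is unique, hence equivariant. By the strong convexity of the integrand, $t\mapsto v_t$ is continuous in $W^{1,p}$.

The profile $\phi$ of $v_t$ minimizes $\int r^{m-1}L(X)\,dr$, where $X:=(\phi',\phi/r)$ and $L=(1+Q')^{p/2}$ for a positive definite form $Q'$. Thus $\phi$ is smooth for $r>0$. We have $D^2L\simeq(1+|X|)^{p-2}\mathrm{Id}$ and $|DL|\le c(1+|X|)^{p-2}|X|$, so the Euler--Lagrange equation gives $r|X'|\le c|X|$. Since $|\nabla v_t|\simeq|X|$, this is the first inequality in \eqref{e:lip}. The second follows from Gronwall's lemma and $\calF_1(v_t)\le\calF_1(v^*)$. Both are uniform in $t$.

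Let $\mathcal T$ be the set of $t$ for which $v_t\in C^1(B_1)$. Then $0\in\mathcal T$ and $1\notin\mathcal T$. We claim that $\mathcal T$ is relatively open. For the tensor \eqref{e:C} below, the map $u_t(x,y):=(0,v_t(x))$ is $f_1$-harmonic. If $t\in\mathcal T$, its excess at the origin is less than $\eps_0$ for some small radius. This persists for nearby $t$, and $N\ge1$ because $\mu=1$. So Remark~\ref{r:sob} proves the claim.

Let $t_*:=\min([0,1]\setminus\mathcal T)>0$. If $v_{t_*}$ is Lipschitz, we take $v=v_{t_*}$ and any small $\eps$, and (a) holds. Otherwise, the Lipschitz maps $v_t$, $t<t_*$, satisfy $\|\nabla v_t\|_\infty\to\infty$ as $t\uparrow t_*$. We then take $v=v_t$ with $t$ close to $t_*$ and $\eps:=(1+\|\nabla v_t\|_\infty)^{-1}$, and (b) holds.
\end{proof}

\subsection{An equilibrium with a large singular set}

Let $n\ge n_0:=m+\dim_\R\calV$. We write points of $\R^n$ as $(x,y)\in\R^m\times\R^{n-m}$, and regard $\calV$ as a real subspace of $\R^{n-m}$. We extend $Q$ to $\R^{(n-m)\times m}$ by adding the squared norm of the component in $\calV^\perp\otimes\R^m$. In terms of the blocks of $\xi\in\Ms$, we define an elasticity tensor by
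\begin{equation}\label{e:C}
\C\xi\cdot\xi:=|\xi_{xx}|^2+|\xi_{yy}|^2+Q(2\xi_{yx}).
\end{equation}
Let $\mathbf Q$ be the self-adjoint operator representing $Q$. If $u(x,y)=(0,v(x))$ with $v$ taking values in $\calV$, then $\C e(u)\cdot e(u)=Q(\nabla v)$ and
\begin{equation}\label{e:antiplane}
\Div Df_\mu(e(u))=\Big(0,\ \Div\big((\mu+Q(\nabla v))^{p/2-1}\mathbf Q\nabla v\big)\Big).
\end{equation}
Thus minimizers of $\calF_\mu$ give $f_\mu$-harmonic maps.

\begin{proposition}\label{p:u0}
For the tensor \eqref{e:C} there is a compactly supported Lipschitz map $u_0:\R^n\to\R^n$ such that $\Div Df_0(e(u_0))\in L^\infty(\R^n;\R^n)$ and $|\Sigma_{u_0}|>0$.
\end{proposition}

\begin{proof}
For each $\rho\in(0,1)$ we construct a map $U$ supported in the cylinder $\{|x|\le\rho,\ |y|\le1\}$, with bounds independent of $\rho$. A strain in the $y$ variables will play the role of the parameter $\mu=1$.

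\smallskip\noindent\emph{Step 1. Localization in $y$.}
For $|y|<1$ let
\[
\zeta(y):=e^{-1/(1-|y|^2)},\qquad\psi(y):=\zeta(y)\,y,\qquad\chi:=|e(\psi)| .
\]
Since $e(\psi)=\zeta\,(\mathrm{Id}-2(1-|y|^2)^{-2}y\otimes y)$, the function $\chi$ is smooth and radial, and $\chi\ge\zeta$.

Let $\eps$ and $v$ be as in Lemma~\ref{l:lip}. We write $A\lesssim B$ if $A\le C(1-|y|^2)^{-j}B$ with $C$ and $j$ independent of $\rho$, $\eps$ and $v$. The functions $\psi$ and $\chi$, and their first and second derivatives, are $\lesssim\zeta$. For $0<|x|<\rho$ and $|y|<1$ set
\[
W(x):=\rho\,v(x/\rho),\qquad L:=1+|\nabla W|,\qquad Z(x,y):=\big(0,\psi(y)+\chi(y)W(x)\big).
\]
Then $e(Z)=E+R$, where $R:=\nabla\chi\odot W$ lies in the $yy$ block and
\[
E_{xx}=0,\qquad E_{yy}=e(\psi),\qquad2E_{yx}=\chi\nabla W .
\]
By the definition of $\chi$ we have $\C E\cdot E=\chi^2(1+Q(\nabla W))$. The $xx$ block of $Df_0(E)$ vanishes, and its $yx$ block is $\chi^{p-1}(1+Q(\nabla W))^{p/2-1}\mathbf Q\nabla W$. Since $v$ minimizes $\calF_1$, the $x$-derivatives do not contribute to $\Div Df_0(E)$.

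Let $\tau\in\R^{n-m}$ be a unit vector orthogonal to $y$. Then $(E+tR)\tau\cdot\tau=\zeta$ for all $t$. Together with the $yx$ block and \eqref{e:lip}, this gives for $t\in[0,1]$
\begin{gather}
c\,\zeta L\le|E+tR|\lesssim\zeta L,\label{e:lower}\\
|R|\lesssim\zeta L|x|,\qquad|\nabla R|+|\nabla_yE|+|x||\nabla_xE|\lesssim\zeta L .\notag
\end{gather}
By \eqref{e:hyp} we conclude that
\begin{align*}
|\Div Df_0(e(Z))|&\le c|D^2f_0(E)||\nabla_yE|+c|D^2f_0(E+R)||\nabla R|\\
&\quad+c|D^2f_0(E+R)-D^2f_0(E)||\nabla E|\ \lesssim\ (\zeta L)^{p-1}.
\end{align*}
We also have $|Z|+|\nabla Z|\lesssim\zeta L$.

\smallskip\noindent\emph{Step 2. Localization in $x$.}
Fix $\eta\in C^\infty(\R^m)$ which equals $1$ on $B_{1/2}$, is positive on $B_1$, vanishes outside $B_1$, and equals $e^{-1/(1-|x|^2)}$ for $|x|<1$ close to $1$. Let $U:=\eps\,\eta(x/\rho)Z$, extended by zero. Any positive power of $\zeta$ absorbs the negative powers of $1-|y|^2$. Since $\eps L\le1$, Step~1 gives
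\begin{equation}\label{e:U}
|U|+|\nabla U|+|\Div Df_0(e(U))|\le C
\end{equation}
for $0<|x|<\rho/2$, with $C$ independent of $\rho$.

For $\rho/2\le|x|<\rho$, the map $W$ and its first two derivatives are bounded in terms of $\rho$ alone, by \eqref{e:lip}. Let $\Pi:=\eta(x/\rho)\zeta(y)$ and $d:=(1-|y|^2)(1-|x/\rho|^2)$. In this region, for a fixed $j$,
\[
|e(U)|\ge e(U)\tau\cdot\tau=\eps\Pi,\qquad|U|+|\nabla U|+|\nabla^2U|\le C_\rho\,\eps\,\Pi\,d^{-j}.
\]
Hence $|U|+|\nabla U|\le C_\rho\eps$ and $|\nabla(Df_0(e(U)))|\le C_\rho\eps^{p-1}$ there. We choose $\bar\eps$ in Lemma~\ref{l:lip} so small, depending on $\rho$, that \eqref{e:U} holds in this region too.

The stress $Df_0(e(U))$ is bounded and tends to zero at the boundary of the cylinder, and the plane $\{x=0\}$ has codimension $m\ge3$. So its distributional divergence in $\R^n$ is the pointwise one.

\smallskip\noindent\emph{Step 3. Superposition.}
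Let $P\subset\R^m$ be compact and nowhere dense, with positive measure. Choose a bounded sequence of distinct points $x_k\notin P$ whose set of accumulation points is $P$. Choose radii $\rho_k\to0$ in $(0,1)$ such that the balls $\overline B_{\rho_k}(x_k)$ are disjoint. Let $U_k$ be the map constructed for $\rho_k$, and set
\[
u_0(x,y):=\sum_kU_k(x-x_k,y).
\]
The supports are disjoint, so \eqref{e:U} holds for $u_0$ in $\R^n$.

Let $x\in P$ and $|y|<1$. Every neighborhood of $(x,y)$ contains $B_{\rho_k}(x_k)\times\{y\}$ for some $k$. If $U_k$ comes from alternative (a), then $u_0$ is not $C^1$ near $(x_k,y)$. If it comes from (b), then by \eqref{e:lower} the supremum of $|e(u_0)|$ on this set is at least $c\zeta(y)$, while the infimum is $0$. So $u_0$ is not $C^1$ near $(x,y)$. Hence $P\times\{|y|<1\}\subset\Sigma_{u_0}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:counter}}

It remains to show that a small multiple of $u_0$ does not crack. That bounded stresses do not nucleate small cracks is a known principle, see Chambolle, Giacomini, and Ponsiglione \cite{CGP}. Here it follows from Proposition~\ref{p:repl}.

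\begin{proof}[Proof of Theorem~\ref{t:counter}]
Let $\C$ be given by \eqref{e:C}. Part (i) follows from Proposition~\ref{p:spiral} and \eqref{e:antiplane}.

For (ii), fix a ball $B_r\subset\Omega$. After a translation and a dilation, the map $u_0$ of Proposition~\ref{p:u0} has compact support in $B_{r/2}$. Let $T_0:=Df_0(e(u_0))$ and $F_0:=\Div T_0$, and define $g\in L^\infty(\Omega;\R^n)$ by
\[
\kappa p\,|u_0-g|^{p-2}(u_0-g)=F_0 .
\]
We claim that, if $\beta$ is large, $u_0$ is the only minimizer of $G$ with $f=f_0$. Below, constants do not depend on $\beta$, and neither does $G(u_0)$.

Let $u\in GSBD^p(\Omega)$ satisfy $G(u)\le G(u_0)$, and put $w:=u-u_0$. Then
\begin{equation}\label{e:calib}
0\ge G(u)-G(u_0)=\int_{B_{r/2}}\big(T_0\cdot e(w)+F_0\cdot w\big)dx+D+2\beta\Hn(J_u),
\end{equation}
where $D$ is the integral of the first order Taylor remainders of the two bulk terms. By strict convexity, $D>0$ unless $w=0$. Since $e(u_0)$ and $u_0-g$ are bounded, \eqref{e:V} and its analogue for $|\cdot|^p$ give
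\[
D\ge c\int_\Omega H^pdx,\qquad H:=(|e(w)|-1)_++(|w|-1)_+ .
\]
We have $\Hn(J_u)\le G(u_0)/(2\beta)$. So for large $\beta$ Proposition~\ref{p:repl} applies to $w$ in $B_r$. It gives a map $v\in W^{1,p}(B_{r/2};\R^n)$ such that $\omega:=\{v\ne w\}\cap B_{r/2}$ satisfies $|\omega|\le c\Hn(J_u)$, and
\[
|v|+|e(v)|+|w|+|e(w)|\le c(1+\calM H)\quad\text{a.e.\ in }B_{r/2}.
\]
The integral in \eqref{e:calib} vanishes if $w$ is replaced by $v$. Its absolute value is therefore at most
\[
c\int_\omega(1+\calM H)\,dx\le c|\omega|+c|\omega|^{1/p'}D^{1/p}\le\frac D2+c_3\Hn(J_u).
\]
If also $2\beta\ge c_3$, then \eqref{e:calib} forces $D=0$. This proves the claim.

Since $\mu=0$, replacing $(u,g,\beta)$ by $(tu,tg,t^p\beta)$ multiplies $G$ by $t^p$. So for any given $\beta>0$, and for $t>0$ small, $tu_0$ is the only minimizer of $G$ with datum $tg$. We use this datum from now on.

Mollifying $tu_0$ and taking $\Gamma=\emptyset$ shows that $\inf_\calA E_p\le G(tu_0)$. If $(u,\Gamma)\in\calA$ were a minimizer, \eqref{e:weakstrong} would give $G(u)\le G(tu_0)$, and thus $u=tu_0$ almost everywhere. Then $\Gamma$ would contain $\Sigma_{u_0}$, which has positive volume. This contradicts $\Hn(\Gamma\cap\Omega)<\infty$.
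\end{proof}

\end{document}
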